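\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\tH}{\widetilde H}
\newcommand{\caO}{\mathcal O}
\newcommand{\caG}{\mathcal G}
\newcommand{\frk}{\mathfrak k}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title[Relaxation of non-Hermitian matrices]{Bulk universality and optimal relaxation time for arbitrarily deformed non-Hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

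\begin{document}

\begin{abstract}
We study the spectrum of $A+\sqrt t X$ on the scale of the eigenvalue spacing, where $A$ is an arbitrary complex $N\times N$ matrix and $X$ is a complex Ginibre matrix. Under an explicit criterion, with no separate assumption on $N$, $\|A\|$ or $t$, all correlation functions are pointwise asymptotic to those of the Ginibre process, and the squared eigenvalue condition number has an inverse gamma law. We deduce that (i) for every contraction $A$, all but $o(N)$ eigenvalues have these statistics once $t\log N\to\infty$, and (ii) this time is optimal: for a normal matrix with independent uniform eigenvalues in the unit disk, the statistics change from Poisson to Ginibre at $t\log N=1$. We also prove bulk universality of $A+X$ for every bounded $A$ when $X$ has complex i.i.d.\ entries with bounded densities.
\end{abstract}

\maketitle

\section{Introduction}

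\subsection{Setup}
Let $A\in\C^{N\times N}$ be deterministic, and let $X$ have independent centered circular complex Gaussian entries of variance $1/N$. The matrix
\[
A_t=A+\sqrt t\,X
\]
is the basic model in the smoothed analysis of the eigenvalue problem. It is also the position at time $t$ of a matrix Brownian motion started at $A$. Its eigenvalues $\sigma_1,\dots,\sigma_N$ are almost surely simple. If $u_i$ and $v_i$ are unit left and right eigenvectors, the \emph{diagonal overlap}
\[
\caO_{ii}=|u_i^*v_i|^{-2}
\]
is the square of the condition number of $\sigma_i$.

Erd\H{o}s and Ji \cite{EJ} bounded the eigenvalue density and the overlaps of such matrices from above, for bounded $A$ and $t=1$. One expects much more: on the microscopic scale the noise should erase all information about $A$ except a few scale factors. For Hermitian matrices this is Dyson's prediction of fast local equilibrium \cite{Dyson}, and it holds after time $N^{-1+\epsilon}$ for any initial spectrum with a regular density \cite{LY}. The Hermitian proofs use an autonomous equation for the eigenvalues, which has no non-Hermitian counterpart. We ask how much noise an \emph{arbitrary} matrix needs before its eigenvalues look locally like those of the Ginibre ensemble.

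\subsection{Our results}
The answer is $t\gg 1/\log N$.

Our main result, Theorem \ref{thm:main}, attaches to $(A,t,z)$ an explicit number $\frk(z)$, computed from two resolvents of $A$. Whenever $\frk(z)$ is large, the correlation functions near $z$ satisfy
\begin{equation}\label{eq:intro}
\ell^{2m}p^{(m)}(z+\ell w_1,\dots,z+\ell w_m)=(1+o(1))\det\Big[\frac1\pi e^{w_i\bar w_j-|w_i|^2/2-|w_j|^2/2}\Big]_{i,j=1}^m,
\end{equation}
where $\ell$ is an explicit length. The rescaled overlap is then asymptotically the reciprocal of a Gamma$(2)$ variable. The error is controlled by $\frk(z)$ alone. It is pointwise and relative, so \eqref{eq:intro} also describes the density and the level repulsion on arbitrarily small scales.

Theorem \ref{thm:time} shows that for every $A$ with $\|A\|\le1$, the expected fraction of eigenvalues outside the region where \eqref{eq:intro} holds is at most
\[
\frac{15}{t\log N}+o(1).
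\]
Theorem \ref{thm:RP} shows that the logarithm is necessary. If $A$ is diagonal with independent uniform entries in the unit disk, the local statistics are Poisson for $t\log N<1$ and Ginibre for $t\log N>1$. Thus the worst-case relaxation time has order $1/\log N$, far longer than the Hermitian one.

Finally, Theorem \ref{thm:iid} identifies the local eigenvalue process of the complex model of \cite{EJ}, with general i.i.d.\ noise and any bounded $A$, throughout the bulk.

\subsection{Previous results I: bounds}
Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} proved $\E\sum_{\sigma_i\in\mathcal D}\caO_{ii}\le N^2|\mathcal D|/(\pi t)$ for every $A$ and Gaussian noise. For i.i.d.\ noise with bounded density, bounded $A$ and $t=1$, Erd\H{o}s and Ji \cite{EJ} obtained this bound in the bulk up to $N^{o(1)}$. They also showed that a bulk disk of radius $r\le N^{-1/2}$ contains at most $N^{o(1)}(Nr^2)^{1-o(1)}$ eigenvalues on average. A matching lower bound on the overlaps is in \cite{CEHS}.

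\subsection{Previous results II: local statistics for $t\sim1$}
For $A=0$ the correlation functions are due to Ginibre \cite{Gin}, and the law of the overlap to Bourgade and Dubach \cite{BD} and Fyodorov \cite{Fyo18}. For complex i.i.d.\ matrices, bulk universality was proved by Tao and Vu \cite{TV} under four moment matching and by Maltsev and Osman \cite{MO} without it. Osman \cite{O1} treated the overlaps.

For Gaussian noise and $A\ne0$, Zhang obtained the bulk statistics and the mean overlap for a class of normal deformations \cite{Z1,Z2}. Afanasiev, Shcherbina and Shcherbina \cite{ASS} obtained the two-point function for more general $A$ under regularity assumptions. The edge of $A+X$ is treated in \cite{CCEJ}.

\subsection{Previous results III: small $t$}
The closest earlier result is the Gaussian-divisible theorem of Maltsev and Osman \cite{MO}. It gives Ginibre statistics for $t\ge N^{-1/3+\epsilon}$ when $A$ satisfies multi-resolvent estimates modeled on i.i.d.\ matrices. Shorter times were reached for initial data of a similar type in \cite{O2}. By Theorem \ref{thm:RP}, no such polynomial time can work for all $A$.

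The model of Theorem \ref{thm:RP} is the non-Hermitian Rosenzweig--Porter ensemble. De Tomasi and Khaymovich \cite{DK} argued that it is localized whenever $t$ is a negative power of $N$. Han \cite{Han} recently proved a Poisson--Ginibre transition in a different model, Gaussian block band matrices.

\subsection{Outline of the proofs}
We follow the framework of \cite{MO}, which is also used in \cite{Han}. A partial Schur decomposition writes $p^{(m)}$ as an integral, over $m$ unit vectors, of a moment of characteristic polynomials. A known duality turns this moment into an integral over $m\times m$ matrices.

Our task is to evaluate these integrals without any a priori estimate on $A$. An exact factorization removes from the determinant a holomorphic factor that may be very large. What remains is asymptotically the exponential of a quadratic form (Lemma \ref{lem:exp}). Fischer's inequality controls the tails of the dual integral (Lemma \ref{lem:mom}). Both steps are uniform over all perturbations of $A$ of bounded rank, so the unit vectors can be integrated out one at a time (Lemma \ref{lem:sphere}).

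For Theorem \ref{thm:time} we express the mass of the exceptional region at each regularization scale by Stokes' theorem, and then average over logarithmically many scales. For the Poisson phase we expand in principal minors, as in \cite{BCG}. Theorem \ref{thm:iid} follows from Theorem \ref{thm:main} by the four moment method of \cite{TV}.

\subsection{Organization}
Section \ref{sec:results} states the results. Section \ref{sec:main} proves Theorem \ref{thm:main}, Section \ref{sec:time} proves Theorems \ref{thm:time} and \ref{thm:RP}, and Section \ref{sec:iid} proves Theorem \ref{thm:iid}.

\subsection{Notations}
We write $\av B$ for the normalized trace, and $\|B\|$ and $\|B\|_2$ for the operator and Hilbert--Schmidt norms. Integrals $\int\dd v$ are over the complex unit sphere, and $B^v$ is the compression of $B$ to $v^\perp$. The Vandermonde determinant is $\Delta$. Symbols such as $c_m$ or $c_{N,m}$ denote positive constants that depend only on their subscripts and may change from line to line. For $s>0$ we set
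\[
H^B_z(s)=\big((B-z)^*(B-z)+s\big)^{-1},\qquad \tH^B_z(s)=\big((B-z)(B-z)^*+s\big)^{-1},
\]
and we omit the superscript when $B=A$.

\section{Main results}\label{sec:results}

\begin{defn}\label{def}
Let $\eta_z=\eta_z(A,t)$ be the positive solution of $\av{H_z(\eta_z^2)}=1/t$, and put $\eta_z=0$ if there is none. If $\eta_z>0$, abbreviate $H=H_z(\eta_z^2)$ and $\tH=\tH_z(\eta_z^2)$, and define
\begin{gather*}
\varrho(z)=\frac1\pi\Big(\eta_z^2\av{H\tH}+\frac{|\av{H^2(A-z)}|^2}{\av{H^2}}\Big),\qquad \ell(z)=(\pi N\varrho(z))^{-1/2},\\
\frk(z)=\min\big\{N\eta_z^4\av{H^2},\ \pi N\varrho(z)\eta_z^2\big\}.
\end{gather*}
\end{defn}

The function $\varrho$ is the density of the Brown measure of $A$ plus a free circular element of variance $t$ \cite{Zhong}; we use only the formula. The first entry of $\frk$ is an effective number of singular values of $A-z$ of order $\eta_z$. The second is the number of eigenvalues that the density $N\varrho(z)$ would put in a disk of radius $\eta_z$.

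The correlation functions of $A_t$ are defined by $\E\sum f(\sigma_{i_1},\dots,\sigma_{i_m})=\int fp^{(m)}$, where the sum is over distinct indices. The \emph{Ginibre process} is the determinantal process with kernel $\mathcal K(w,w')=\pi^{-1}e^{w\bar w'-|w|^2/2-|w'|^2/2}$. Conditioning on $\sigma_i=z$ is understood in the Palm sense. We always use the continuous versions provided by \eqref{eq:KR} below.

\subsection{Gaussian noise}

\begin{thm}\label{thm:main}
For every $m\in\mathbb N$ and $R,\epsilon>0$ there is $K_0=K_0(m,R,\epsilon)$ with the following property. Let $N\in\mathbb N$, $A\in\C^{N\times N}$, $t>0$ and $z\in\C$ satisfy $\eta_z>0$ and $\frk(z)\ge K_0$. Write $\ell=\ell(z)$.
\begin{itemize}
\item[(i)] For all distinct $w_1,\dots,w_m$ of modulus at most $R$,
\[
\bigg|\frac{\ell^{2m}\,p^{(m)}(z+\ell w_1,\dots,z+\ell w_m)}{\det[\mathcal K(w_i,w_j)]_{i,j=1}^m}-1\bigg|\le\epsilon .
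\]
\item[(ii)] For all $x>0$,
\[
\bigg|\P\Big[\caO_{ii}\le x\,\frac{N\eta_z^2}{\pi t^2\varrho(z)}\ \Big|\ \sigma_i=z\Big]-\Big(1+\frac1x\Big)e^{-1/x}\bigg|\le\epsilon .
\]
\end{itemize}
\end{thm}

The Ginibre process is determined by its moments. Hence (i) implies that $\sum_i\delta_{(\sigma_i-z)/\ell}$ converges to it in law as $\frk(z)\to\infty$.

\begin{rem}
Neither entry of $\frk$ can be dropped. For $A=0$ and $t=1$ the first entry is $N(1-|z|^2)^2$, so the theorem covers the whole disk except the edge layer of width $N^{-1/2}$, where the statistics are different.

For the second entry, take $t=N=2n+1$ and let $A$ be the direct sum of a $1\times1$ zero block and $n$ blocks $\left(\begin{smallmatrix}0&L\\0&0\end{smallmatrix}\right)$. As $L\to\infty$, the two entries of $\frk(0)$ tend to $n+1$ and $1$, and only one eigenvalue stays bounded.

For normal $A$ the first entry is always the smaller one. The criterion is not necessary in general. If $A$ is itself a Ginibre matrix, it requires $t\gg N^{-1/2}$, although the flow is then in equilibrium from the start.
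\end{rem}

The next theorem shows that the criterion holds for almost all eigenvalues, whatever the initial matrix.

\begin{thm}\label{thm:time}
Let $\|A\|\le1$, $0<t\le1$ and $\Omega=\{z:\eta_z>N^{-1/5}\}$. Then $\frk\ge N^{1/5}/10$ on $\Omega$, so Theorem \ref{thm:main} applies uniformly there, and
\[
\frac1N\,\E\,\#\{i:\sigma_i\notin\Omega\}\le\frac{15}{t\log N}+o(1).
\]
The term $o(1)$ tends to zero as $N\to\infty$, uniformly in $A$ and $t$.
\end{thm}

\begin{thm}\label{thm:RP}
Let $A=\diag(a_1,\dots,a_N)$, where the $a_i$ are independent, uniform on the unit disk, and independent of $X$. Fix $|z_0|<1$ and suppose that $t\log N\to\theta\in[0,\infty)$. Then $\sum_i\delta_{\sqrt N(\sigma_i-z_0)}$ converges in law
\begin{itemize}
\item[(i)] to the Ginibre process if $\theta>1$;
\item[(ii)] to the Poisson process of intensity $1/\pi$ if $\theta<1$.
\end{itemize}
\end{thm}

In case (i) the proof also shows that the overlap scale of Theorem \ref{thm:main}(ii) is $N^{1-1/\theta+o(1)}$.

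\subsection{General noise}
The assumptions of the last theorem are those of \cite{EJ} in the complex case.

\begin{thm}\label{thm:iid}
Let $\chi$ have finite moments of all orders, with $\E\chi=\E\chi^2=0$ and $\E|\chi|^2=1$. Assume that its real and imaginary parts are independent and have bounded densities. Let the entries of $\sqrt NX$ be independent copies of $\chi$. Fix $\mathfrak K,\tau>0$, and let $A$ and $z_0$, which may depend on $N$, satisfy $\|A\|\le\mathfrak K$ and $\eta_{z_0}(A,1)\ge\tau$. Then
\[
\sum_i\delta_{(\sigma_i(A+X)-z_0)/\ell(z_0)}
\]
converges in law to the Ginibre process, where $\ell$ is computed with $t=1$.
\end{thm}

We do not treat real noise. The pointwise asymptotics, the overlap law and the regime $t\to0$ are proved only for Gaussian noise.

\section{Ginibre statistics for an arbitrary shift: Proof of Theorem \ref{thm:main}}\label{sec:main}

It suffices to consider a sequence of data with $\frk(z)\to\infty$. The symbols $o(1)$ and $O(1)$ refer to this sequence, and are uniform in all variables over their stated ranges.

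After a shift and a rescaling we may assume $z=0$ and $t=N$. The matrix is then $M=A+G$, where $G$ denotes a matrix of independent standard complex Gaussians. Put $\eta=\eta_0$. In this section all resolvents are evaluated at $s=\eta^2$, and we drop the subscript $z=0$. Define
\[
h=\Tr H^2,\qquad \alpha=\eta^2\Tr H\tH,\qquad b=\Tr H^2A,\qquad \nu=\alpha+\frac{|b|^2}h=\ell^{-2}.
\]
Our assumptions read
\begin{equation}\label{eq:hyp}
\Tr H=1,\qquad k:=\eta^4h\to\infty,\qquad \nu\eta^2\to\infty .
\end{equation}
Since $k\le N$, also $N\to\infty$. We call $z$ \emph{microscopic} if $|z|=O(\nu^{-1/2})$. Such points satisfy $|z|=o(\eta)$.

For $Y=B-z$ we have
\begin{equation}\label{eq:G}
\caG^B_z(\eta):=\begin{pmatrix}\eta&Y\\-Y^*&\eta\end{pmatrix}^{-1}=\begin{pmatrix}\eta\tH^B_z&-YH^B_z\\H^B_zY^*&\eta H^B_z\end{pmatrix},\qquad \|\caG^B_z(\eta)\|\le\frac1\eta .
\end{equation}
Call a square matrix $B$ \emph{admissible} if, for some $j=O(1)$, the matrix $B\oplus0_j$ differs from a unitary conjugate of $A$ by a matrix of rank $O(1)$. If $B$ is admissible, so is $B^v$. A perturbation of bounded rank changes each block of \eqref{eq:G} by a matrix of bounded rank and of norm at most $2/\eta$. Every admissible $B$ therefore satisfies
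\begin{equation}\label{eq:adm}
\begin{aligned}
\Tr H^B&=1+O(\eta^{-2})=1+o(\sqrt h),&\Tr(H^B)^2&=h+O(\eta^{-4})=h+o(h),\\
\eta^2\Tr H^B\tH^B&=\alpha+O(\eta^{-2})=\alpha+o(\nu),&\Tr(H^B)^2B&=b+O(\eta^{-3})=b+o(\sqrt{\nu h}).
\end{aligned}
\end{equation}
Replacing $B$ by $B-z$ changes the norm $(\|B\psi\|^2+\eta^2\|\psi\|^2)^{1/2}$ by at most $|z|\|\psi\|$. Thus, for microscopic $z$,
\begin{equation}\label{eq:form}
H^B_z=(1+o(1))H^B,\qquad \tH^B_z=(1+o(1))\tH^B
\end{equation}
as two-sided inequalities between quadratic forms.

Finally, put $\Lambda_B(z)=e^{-\eta^2}\det(H^B_z)^{-1}$. Jacobi's formula for complementary minors, applied to \eqref{eq:G}, gives
\begin{equation}\label{eq:jac}
\frac{\Lambda_{B^v}(z)}{\Lambda_B(z)}=\eta^2(v^*H^B_zv)(v^*\tH^B_zv)+|v^*(B-z)H^B_zv|^2 .
\end{equation}

We now state the three inputs of the proof. Their proofs are given at the end of the section. In the first, the $m\times m$ matrices $D,W,W'$ and the matrix $B$ act on different factors of a tensor product, and we omit the tensor signs.

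\begin{lem}\label{lem:exp}
Fix $m$ and $R$. Let $B$ be admissible and $K=(H^B)^{1/2}B^*(H^B)^{1/2}$. For complex $m\times m$ matrices with $\|D\|\le Rh^{-1/2}$ and $\|W\|,\|W'\|\le R\nu^{-1/2}$,
\begin{multline*}
\frac{\det\big(\eta^2+D+(B^*-W')(B-W)\big)}{\det(H^B)^{-m}\det(1-W'K^*)\det(1-WK)}\\
=\exp\Big(\Tr D+\alpha\Tr W'W+\bar b\Tr DW+b\Tr W'D-\frac h2\Tr D^2+\mathcal E\Big),
\end{multline*}
where $\mathcal E$ is holomorphic in $(D,W,W')$ and $\mathcal E=o(1)$.
\end{lem}

By Cauchy's estimates we may differentiate the logarithm of this identity. For microscopic $z$ and $z'$ we obtain
\begin{equation}\label{eq:der}
\Tr H^B_z=1+2\re(\bar bz)+o(\sqrt h),\qquad \Tr(B-z')H^B_{z'}H^B_z=b+o(\sqrt{\nu h}).
\end{equation}
The first formula is the $D$-derivative for $m=1$ at $(D,W,W')=(0,z,\bar z)$. The second is the mixed derivative in $D_{12}$ and $W'_{21}$ for $m=2$, at $D=0$, $W=\diag(z',z)$ and $W'=W^*$.

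For $\mathbf w=\diag(w_1,\dots,w_m)$, the Harish-Chandra--Itzykson--Zuber formula reads
\begin{equation}\label{eq:HCIZ}
\mathcal I(\mathbf w):=\int_{U(m)}e^{\Tr\mathbf w^*U^*\mathbf wU}\dd U=c_m\frac{\det[e^{w_i\bar w_j}]}{|\Delta(\mathbf w)|^2}.
\end{equation}
By the Cauchy--Binet formula, $\mathcal I$ is bounded below by a positive constant.

\begin{lem}\label{lem:mom}
Let $B$ be admissible and let $Z=\diag(z_1,\dots,z_m)$ have microscopic entries. Then
\[
\E\prod_{j=1}^m|\det(B+G-z_j)|^2=(1+o(1))\,c_mh^{-m^2/2}\,\mathcal I(\sqrt\nu Z)\prod_{j=1}^m\Lambda_B(z_j)\,e^{-\alpha|z_j|^2+\re(\bar b^2z_j^2)/h}.
\]
\end{lem}

\begin{lem}\label{lem:sphere}
Let $\Sigma$ be an $n\times n$ matrix with $0<\Sigma\le\eta^{-2}$, $\Tr\Sigma^2=(1+o(1))h$ and $\Tr\Sigma=1+x\sqrt h$, where $x=O(1)$. Let $y\in\C^n$ satisfy $y^*\Sigma y=1$. Let $T_1,\dots,T_p$ satisfy $\Tr\Sigma T_i=O(1)$ and $\|\Sigma^{1/2}T_i\Sigma^{1/2}\|_2=o(1)$. Then, for fixed integers $p,r\ge0$,
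\[
\int e^{-v^*\Sigma^{-1}v}\,|y^*v|^{2r}\prod_{i=1}^pv^*T_iv\ \dd v=c_n\frac{\det\Sigma}{\sqrt h}e^{-x^2/2}\Big(r!\prod_{i=1}^p\Tr\Sigma T_i+o(1)\Big).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We apply the Kac--Rice formula to the equation $Mv=zv$; see \cite{MO,Fyo25}. The vector $(M-z)v$ has density $\pi^{-N}e^{-\|(A-z)v\|^2}$ at zero, and the Jacobian with respect to $z$ and the line $\C v$ is $|\det(M^v-z)|^2$. Hence, for $f\ge0$ that does not depend on the phase of $v$,
\begin{equation}\label{eq:KR}
\E\sum_if(\sigma_i,v_i,M)=c_N\iint e^{-\|(A-z)v\|^2}\,\E\big[|\det(M^v-z)|^2f(z,v,M)\,\big|\,Mv=zv\big]\dd v\,\dd^2z .
\end{equation}
The conditioning does not affect the restriction of $M$ to $v^\perp$. In particular $M^v$ is distributed as $A^v+G$, and its eigenvalues are the remaining eigenvalues of $M$. We iterate \eqref{eq:KR}, with $A^{(0)}=A$ and $A^{(l)}=(A^{(l-1)})^{v_l}$, and get
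\begin{equation}\label{eq:pm}
p^{(m)}(z_1,\dots,z_m)=c_{N,m}|\Delta(Z)|^2\int\prod_{l=1}^me^{-\|(A^{(l-1)}-z_l)v_l\|^2}\ \E\prod_{j=1}^m|\det(A^{(m)}+G-z_j)|^2\,\dd v_m\cdots\dd v_1 .
\end{equation}

We claim that for admissible $n\times n$ matrices $B$ and microscopic $z_1,\dots,z_l$,
\begin{equation}\label{eq:step}
\int e^{-\|(B-z_l)v\|^2}\prod_{j\le l}\Lambda_{B^v}(z_j)\,\dd v=(1+o(1))\,c_n\frac{(\nu h)^l}{\sqrt h}\,e^{-2(\re\bar bz_l)^2/h}\prod_{j<l}\Lambda_B(z_j).
\end{equation}
To prove this, use Lemma \ref{lem:sphere} with $\Sigma=H^B_{z_l}$. On the sphere, $e^{-\|(B-z_l)v\|^2}=e^{\eta^2}e^{-v^*\Sigma^{-1}v}$, and $e^{\eta^2}\det\Sigma=1/\Lambda_B(z_l)$. By \eqref{eq:der}, $x=2\re(\bar bz_l)/\sqrt h+o(1)$, which is bounded because $|b|^2\le\nu h$. By \eqref{eq:jac},
\begin{gather*}
\frac{\Lambda_{B^v}(z_j)}{\nu h\,\Lambda_B(z_j)}=(v^*T_1v)(v^*T_2v)+(v^*T_3v)(v^*T_3^*v),\\
T_1=\frac{H^B_{z_j}}h,\qquad T_2=\frac{\eta^2\tH^B_{z_j}}\nu,\qquad T_3=\frac{(B-z_j)H^B_{z_j}}{\sqrt{\nu h}}.
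\end{gather*}
By \eqref{eq:adm}, \eqref{eq:form} and \eqref{eq:der}, the traces $\Tr\Sigma T_i$ equal $1$, $\alpha/\nu$ and $b/\sqrt{\nu h}$, up to $o(1)$.

It remains to check the Hilbert--Schmidt condition. For $i=1,2$ the matrices $\Sigma^{1/2}T_i\Sigma^{1/2}$ are positive, have bounded trace, and have norms at most $1/k$ and $1/(\nu\eta^2)$. For $i=3$, the inequality $Y(Y^*Y+\eta^2)^{-2}Y^*\le(YY^*+\eta^2)^{-1}$ gives
\[
\|\Sigma^{1/2}T_3\Sigma^{1/2}\|_2^2\le\frac{\Tr\Sigma\tH^B_{z_j}}{\nu h\eta^2}=O(1/k).
\]
So Lemma \ref{lem:sphere} applies to each term of the expanded product over $j$. Since $\alpha/\nu+|b|^2/(\nu h)=1$, we obtain \eqref{eq:step}.

Now insert Lemma \ref{lem:mom} into \eqref{eq:pm}. Its error is uniform in $v_1,\dots,v_m$ and all factors are positive. We then integrate out $v_m,\dots,v_1$ in this order with \eqref{eq:step}. The factors $\Lambda$ disappear, and the powers of $h$ cancel:
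\[
h^{-m^2/2}\prod_{l=1}^m\frac{(\nu h)^l}{\sqrt h}=\nu^{m(m+1)/2}.
\]
Since $2(\re\bar bz)^2=|b|^2|z|^2+\re(\bar b^2z^2)$, the exponentials combine to $e^{-\nu\sum_j|z_j|^2}$. With $w_j=\sqrt\nu z_j$ and \eqref{eq:HCIZ}, we arrive at
\[
p^{(m)}(z_1,\dots,z_m)=(1+o(1))\,c_{N,m}\,\nu^m\det[\mathcal K(w_i,w_j)].
\]
The constant does not depend on $A$. For $A=0$ we have $\eta^2=k=N$ and $\nu=1$, and $p^{(m)}$ converges to $\det[\mathcal K(w_i,w_j)]$ by \cite{Gin}. Hence $c_{N,m}\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Use \eqref{eq:KR} at $z=0$, and let $\Pi=1-vv^*$. The left eigenvector $u$ solves $\Pi M^*u=0$. Write $M_{uv}$ for $M$ viewed as a map from $v^\perp$ to $u^\perp$. Then $|\det M^v|=|u^*v|\,|\det M_{uv}|$. The equation $\Pi M^*u=0$ has Jacobian $|\det M_{uv}|^2$, so a second application of the Kac--Rice formula shows that $(u,v)$ has conditional density proportional to
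\[
e^{-\|Av\|^2-\|\Pi A^*u\|^2}\,|u^*v|^2\ \E|\det(A_{uv}+G)|^4 .
\]
We may identify $A_{uv}$ with $(O^*A)^v$, where $O$ is a unitary that maps $v$ to $u$ and is the identity on $\{u,v\}^\perp$. Thus $A_{uv}$ is admissible. By Lemma \ref{lem:mom}, the expectation equals $(1+o(1))\Lambda_{A_{uv}}(0)^2$ times a factor that does not depend on $u$ or $v$.

Let $\Sigma=(A\Pi A^*+\eta^2)^{-1}$. Since $1-v^*A^*\tH Av=\eta^2v^*Hv$, the rank-one update formulas give
\[
\Sigma=\tH+\frac{AHvv^*HA^*}{\eta^2v^*Hv},\qquad \det\Sigma=\frac{\det\tH}{\eta^2v^*Hv}.
\]
As in \eqref{eq:jac},
\[
\frac{\Lambda_{A_{uv}}(0)}{\Lambda_A(0)}=\eta^2(v^*Hv)(u^*\tH u)+|u^*AHv|^2=\eta^2(v^*Hv)(u^*\Sigma u).
\]
Up to a factor $1+o(1)$, the density of $(u,v)$ is therefore proportional to
\[
e^{-\|Av\|^2}(v^*Hv)^2\cdot e^{-u^*\Sigma^{-1}u}\,|u^*v|^2\,(u^*\Sigma u)^2 .
\]

Apply Lemma \ref{lem:sphere} in the variable $u$, with $y=v/(v^*\Sigma v)^{1/2}$ and $T_1=T_2=\Sigma/h$. Its hypotheses follow from \eqref{eq:adm} for the admissible matrix $A\Pi$, and $x=o(1)$. Given $v$, the $r$-th moment of $|u^*v|^2/v^*\Sigma v$ tends to $(r+1)!$, uniformly in $v$. So this ratio converges in law to a Gamma$(2)$ variable $\gamma_2$.

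The same lemma shows that the marginal density of $v$ is proportional to $(1+o(1))e^{-\|Av\|^2}\Gamma(v)$, where
\[
\Gamma(v)=\eta^2(v^*Hv)(v^*\Sigma v)=\Lambda_{A^v}(0)/\Lambda_A(0).
\]
Under this law, the first two moments of $\Gamma/(\nu h)$ and of $v^*Hv/h$ tend to $1$, by the computation that proved \eqref{eq:step}. Hence $\eta^2v^*\Sigma v/\nu\to1$ in probability, and $\nu\caO_{ii}/\eta^2$ converges in law to $1/\gamma_2$. This is the claim, because $\P[1/\gamma_2\le x]=(1+1/x)e^{-1/x}$ is continuous in $x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exp}]
In this proof $H$ and $\tH$ stand for $H^B$ and $\tH^B$. Put $\Theta=\eta^2H^{1/2}\tH H^{1/2}$. From $BHB^*=1-\eta^2\tH$ we get the exact identity
\[
H^{1/2}\big(\eta^2+D+(B^*-W')(B-W)\big)H^{1/2}=(1-W'K^*)(1-WK)+W'W\Theta+DH .
\]
Since $\|K\|\le1/\eta$, the matrices $L=(1-W'K^*)^{-1}$ and $L'=(1-WK)^{-1}$ are $1+o(1)$ in norm. The ratio in the lemma equals $\det(1+\mathcal X)$, where
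\[
\mathcal X=L(W'W\Theta+DH)L'.
\]
By \eqref{eq:hyp} and \eqref{eq:adm}, the matrix $W'W\Theta$ has operator norm $o(1)$ and trace norm $O(1)$. The matrix $DH$ has operator norm $o(1)$ and Hilbert--Schmidt norm $O(1)$. Therefore
\[
\log\det(1+\mathcal X)=\Tr\mathcal X-\tfrac12\Tr\mathcal X^2+o(1)=\alpha\Tr W'W+\Tr(L\,DH\,L')-\frac h2\Tr D^2+o(1).
\]

We expand $L'=1+WK+WKL'WK$, and similarly $L$. By \eqref{eq:adm}, the terms of order zero and one in $\Tr(L\,DH\,L')$ add up to
\[
\Tr D+\bar b\Tr DW+b\Tr W'D+o(1).
\]
The remaining terms are
\[
\Tr(DH\,WKL'WK),\qquad \Tr(W'K^*LW'K^*DH),\qquad \Tr\big((L-1)DH(L'-1)\big).
\]
Writing $H=H^{1/2}H^{1/2}$, we bound each of them by
\[
O(h^{-1/2}\nu^{-1})\,\|H^{1/2}K\|_2\big(\|H^{1/2}K\|_2+\|KH^{1/2}\|_2\big).
\]
Here
\[
\|H^{1/2}K\|_2^2=\Tr(H\,BH^2B^*)\le\Tr H\tH=O(\nu/\eta^2),\qquad \|KH^{1/2}\|_2^2\le\Tr H^2=O(h).
\]
So the remaining terms are $O(k^{-1/2}+(\nu\eta^2)^{-1/2})=o(1)$. Finally, $\mathcal E$ is holomorphic, since it is $\log\det(1+\mathcal X)$ minus a polynomial.
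\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mom}]
Write $B_Z=1\otimes B-Z\otimes1$. We use the duality
\begin{equation}\label{eq:dual}
\E\prod_j|\det(B+G-z_j)|^2=\pi^{-m^2}\int_{\C^{m\times m}}e^{-\|Q\|_2^2}\,\mathcal D(Q)\,\dd Q,\qquad \mathcal D(Q)=\det\begin{pmatrix}Q&B_Z\\-B_Z^*&Q^*\end{pmatrix};
\end{equation}
see \cite{Grela,MO}. (Write both sides as Grassmann integrals over $\psi_j,\phi_j$. The average over $G$ and the average over $Q$ produce the same factor $\exp\sum_{i,j}(\bar\psi_i\psi_j)(\bar\phi_j\phi_i)$.)

Let $Q=U(\eta^2+D)^{1/2}$ be the polar decomposition. Then $\dd Q=c_m\,\dd U\,\dd D$, where $\dd U$ is Haar measure and $\dd D$ is Lebesgue measure on the Hermitian matrices $D>-\eta^2$. Put $\xi=\sqrt h\,\|D\|_2$.

We first bound the integrand everywhere. Fischer's inequality, applied to the two block columns, gives
\[
|\mathcal D(Q)|^2\le\det(Q^*Q+B_ZB_Z^*)\det(QQ^*+B_Z^*B_Z).
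\]
Let $\mathbf H=\bigoplus_j\tH^B_{z_j}$ and $Y=\mathbf H^{1/2}D\mathbf H^{1/2}$. The first determinant equals $\det\mathbf H^{-1}\det(1+Y)$. By \eqref{eq:der} and \eqref{eq:form},
\[
\Tr Y=\Tr D+O(\xi),\qquad \Tr Y^2=\sum_{i,j}|D_{ij}|^2\Tr\tH^B_{z_i}\tH^B_{z_j}\ge\frac{\xi^2}2,\qquad \|Y\|\le\frac\xi{\sqrt k}.
\]
The same estimates hold for the second determinant, with $UDU^*$ in place of $D$. Since $\log(1+y)\le y-y^2/(2+2|y|)$ for $y>-1$, we conclude that for large $k$
\begin{equation}\label{eq:tail}
\frac{e^{-\|Q\|_2^2}|\mathcal D(Q)|}{\prod_j\Lambda_B(z_j)}\le\exp\Big(C\xi-\frac{\xi^2}{4(1+\xi/\sqrt k)}\Big)\le C'e^{-\xi}.
\end{equation}

Next suppose that $\xi=O(1)$. A Schur complement gives
\[
\mathcal D(Q)=\det\big(\eta^2+D+(B^*-Z^*)(B-W)\big),\qquad W=Q^{-1}ZQ=U^*ZU+o(\nu^{-1/2}).
\]
We apply Lemma \ref{lem:exp}. As $W$ is similar to $Z$, we have $\det(1-Z^*K^*)\det(1-WK)=\prod_j|\det(1-z_jK)|^2$. The case $m=1$ of the same lemma gives
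\[
\Lambda_B(z)=e^{-\eta^2}\det(H^B)^{-1}|\det(1-zK)|^2e^{\alpha|z|^2+o(1)}.
\]
The factors $\det(1-z_jK)$ thus cancel in the ratio below. With $J=\bar b\,U^*ZU+bZ^*$,
\[
\frac{e^{-\|Q\|_2^2}\mathcal D(Q)}{\prod_j\Lambda_B(z_j)}=\exp\Big(-\alpha\sum_j|z_j|^2+\alpha\Tr Z^*U^*ZU+\Tr DJ-\frac h2\Tr D^2+o(1)\Big).
\]
By \eqref{eq:tail}, we may use dominated convergence in the variable $\sqrt hD$. The Gaussian integral over $D$ gives $c_mh^{-m^2/2}e^{\Tr J^2/(2h)}$, and
\[
\frac{\Tr J^2}{2h}=\frac1h\sum_j\re(\bar b^2z_j^2)+\frac{|b|^2}h\Tr Z^*U^*ZU .
\]
The integral over $U$ is now $\mathcal I(\sqrt\nu Z)$. Since $\mathcal I$ is bounded below and the other exponents are bounded, the additive error is also a relative one.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sphere}]
Let $F$ be the polynomial in the integrand, and let $g$ be a complex Gaussian vector with covariance $\Sigma$. By Fourier inversion in $\|g\|^2$, the integral equals
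\[
c_n\frac{\det\Sigma}{\sqrt h}\int_{\mathbb R}\E\Big[F(g)\,e^{\ii\xi(\|g\|^2-1)/\sqrt h}\Big]\dd\xi .
\]
Put $\mathcal R=(1-\ii\xi\Sigma/\sqrt h)^{-1}$. Then $\|\mathcal R\|\le1$, $\|\mathcal R-1\|\le|\xi|/\sqrt k$ and $\|\mathcal R-1\|_2\le2|\xi|$.

By Wick's formula, the expectation is $e^{-\ii\xi/\sqrt h}\det\mathcal R$ times a sum over permutations of the $p+r$ quadratic forms in $F$. Each cycle contributes the trace of a product of matrices $\Sigma^{1/2}T\Sigma^{1/2}\mathcal R$, where $T$ is one of the $T_i$ or $yy^*$. There are three kinds of cycles.
\begin{itemize}
\item A fixed point $T_i$ contributes $\Tr\Sigma T_i+o(|\xi|)$.
\item A longer cycle containing some $T_i$ contributes $o(1)$, by the Cauchy--Schwarz inequality for $\|\cdot\|_2$.
\item A cycle made of copies of $yy^*$ contributes $1+o(|\xi|)$.
\end{itemize}
The sum is therefore $r!\prod_i\Tr\Sigma T_i+o(1)(1+|\xi|)^{p+r}$.

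For fixed $\xi$ we have $e^{-\ii\xi/\sqrt h}\det\mathcal R=e^{\ii x\xi-\xi^2/2+o(1)}$, because $\|\Sigma\|=o(\sqrt h)$. Concavity of the logarithm and $\Sigma\le\eta^{-2}$ give
\[
|\det\mathcal R|\le(1+\xi^2/k)^{-k/4}.
\]
The right side decreases in $k$, and for large $k$ it is integrable against any fixed polynomial. Dominated convergence finishes the proof.
\end{proof}

\section{The relaxation time: Proof of Theorems \ref{thm:time} and \ref{thm:RP}}\label{sec:time}

We return to the original scaling. Let
\[
g(z,s)=-\av{H_z(s)(A-z)^*}.
\]
Direct differentiation gives
\[
\partial_{\bar z}g=s\av{H\tH},\qquad \partial_sg=\av{H^2(A-z)^*},\qquad \partial_{\bar z}\av H=\av{H^2(A-z)},\qquad \partial_s\av H=-\av{H^2}.
\]
Hence $\eta_z$ is smooth where it is positive, and there
\begin{equation}\label{eq:dbar}
\partial_{\bar z}\big[g(z,\eta_z^2)\big]=\pi\varrho(z).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:time}]
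If $\eta_z>0$, the equation $\av H=1/t$ forces $|z|\le2$ and $\eta_z\le1$. It follows that $\av{H^2}\ge\av H^2\ge1$ and $\av{H\tH}\ge\av H/10\ge1/10$. So $\frk(z)\ge N\eta_z^4/10$, which proves the first claim.

For $s>0$ define
\[
\Omega_s=\{z:\eta_z^2>s\}=\{z:\av{H_z(s)}>1/t\},\qquad \mu(s)=1-\int_{\Omega_s}\varrho .
\]
The function $z\mapsto g(z,\max\{s,\eta_z^2\})$ is Lipschitz, and it equals $1/z+O(|z|^{-2})$ at infinity. Its $\bar z$-derivative is $\pi\varrho$ on $\Omega_s$, and $s\av{H_z(s)\tH_z(s)}$ almost everywhere outside $\Omega_s$. By Stokes' theorem and the Cauchy--Schwarz inequality,
\[
\mu(s)=\frac s\pi\int_{\Omega_s^c}\av{H_z(s)\tH_z(s)}\,\dd^2z\le\frac s\pi\int_{\Omega_s^c}\av{H_z(s)^2}\,\dd^2z .
\]
Since $\mu$ is nondecreasing, for $0<s_0<1$ we get
\[
\mu(s_0)\log\frac1{s_0}\le\int_{s_0}^1\mu(s)\frac{\dd s}s\le\frac1\pi\int_\C\int_{s_0}^1\av{H_z(s)^2}\,\mathbf 1\big(\av{H_z(s)}\le1/t\big)\,\dd s\,\dd^2z .
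\]
The inner integral is at most $1/t$, because $\av{H^2}=-\partial_s\av H$. For $|z|\ge2$ it is also at most $(|z|-1)^{-4}$. The right side is therefore at most $4/t+5/3\le6/t$.

Take $s_0=N^{-2/5}$, so that $\Omega_{s_0}=\Omega$ and $\int_\Omega\varrho\ge1-15/(t\log N)$. By Theorem \ref{thm:main} with $m=1$, we have $p^{(1)}=(1+o(1))N\varrho$ uniformly on $\Omega$. As there are exactly $N$ eigenvalues, the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RP}(i)]
Here $H=\tH=\diag\big((|a_i-z_0|^2+s)^{-1}\big)$. As $s\to0$, integration over the disk gives
\[
\E\av H=\log(1/s)+c(z_0)+o(1),\qquad \E\,s\av{H^2}\to1,\qquad \E\,\sqrt s\av{H^2(A-z_0)}\to0 .
\]
All three random variables have variance $O(1/(Ns))$.

Let $s_*$ solve $\E\av{H_{z_0}(s_*)}=1/t$. Then $s_*=N^{-1/\theta+o(1)}$, so $s_*\to0$ and $Ns_*\to\infty$. Comparing the values of $\av H$ at $(1\pm\epsilon)s_*$ shows that $\eta_{z_0}^2/s_*\to1$ in probability. Replacing $s_*$ by $\eta_{z_0}^2$ multiplies each summand in the last two variables by $1+o(1)$, and $\sqrt{s_*}\av{H^2|A-z_0|}$ has bounded mean. Consequently $\pi\varrho(z_0)\to1$ and $\frk(z_0)/(Ns_*)\to1$ in probability. Now apply Theorem \ref{thm:main} conditionally on $A$.
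\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RP}(ii)]
The points $w_i=\sqrt N(a_i-z_0)$ converge in law to the Poisson process of intensity $1/\pi$. We show that the rescaled eigenvalues approach these points.

For $z=z_0+w/\sqrt N$, expansion in principal minors gives
\[
f(w):=\frac{\det(A_t-z)}{\det(A-z)}=\sum_{I\subset\{1,\dots,N\}}\det(\sqrt NX_{II})\prod_{i\in I}x_i(w),\qquad x_i(w)=\frac{\sqrt t}{w_i-w}.
\]
The random variables $\det(\sqrt NX_{II})$ are orthogonal, with second moments $|I|!$. Let $x=x(w)$, $x'=x(0)$ and $q=\max(\|x\|^2,\|x'\|^2)$, and let $\E_X$ denote expectation in $X$ only. Then
\begin{equation}\label{eq:L2}
\E_X|f(0)|^2\le\sum_{r\ge0}q^r,\qquad \E_X|f(w)-f(0)|^2\le\sum_{r\ge1}\|x^{\otimes r}-x'^{\otimes r}\|^2\le\|x-x'\|^2\sum_{r\ge1}r^2q^{r-1}.
\end{equation}

Fix $L>0$. By computing means and variances,
\[
\sum_{|w_i|>2L}|w_i|^{-2}=\log N+O_{\P}(1),\qquad \sum_{|w_i|>2L}|w_i|^{-4}=O_{\P}(1).
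\]
The number of remaining points $w_i$ is tight, and so is the inverse of their distance from $\{0\}\cup\{|w|=L\}$. Therefore
\[
\|x(0)\|^2\to\theta<1,\qquad \sup_{|w|=L}\|x(w)-x(0)\|^2=O_{\P}(t)\to0
\]
in probability. By \eqref{eq:L2}, $f-f(0)\to0$ in $L^2$ of the circle $|w|=L$, in probability.

The law of $X$ is invariant under multiplication by a phase, so subharmonicity gives $\E_X\log|f(0)|\ge0$. Together with the first bound in \eqref{eq:L2}, this shows that $\log|f(0)|$ is tight.

Let $P(w)=\prod_{|w_i|<L}(w-w_i)$. The function $Pf/f(0)$ is holomorphic in $|w|<L$, and its zeros there are almost surely the rescaled eigenvalues. By Cauchy's formula, $Pf/f(0)-P\to0$ locally uniformly in this disk, in probability. Since the number of zeros of $P$ is tight, Hurwitz's theorem completes the proof.
\end{proof}

\section{General noise: Proof of Theorem \ref{thm:iid}}\label{sec:iid}

We use two known results.

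The first is the local law \cite[Theorem 2.6]{CEHS}, which we state in the notation \eqref{eq:G}. Let $X$ have i.i.d.\ entries $\chi/\sqrt N$, where $\E\chi=\E\chi^2=0$, $\E|\chi|^2=1$ and all moments are finite. Let $0<v\le1$ be fixed, and suppose that $\|A\|$ is bounded and $\eta_z(A,v)$ is bounded below. For $N^{-1+\epsilon}\le\eta\le1$, let $\omega>\eta_z(A,v)$ be the unique solution of
\begin{equation}\label{eq:MDE}
\omega=\eta+v\,\omega\av{H_z(\omega^2)} .
\end{equation}
Then the matrix $\caG^{A+\sqrt vX}_z(\eta)-\caG^A_z(\omega)$ has entries $O(N^\xi(N\eta)^{-1/2})$, and its four blocks have normalized traces $O(N^\xi(N\eta)^{-1})$. This holds with probability at least $1-N^{-D}$ for any fixed $\xi,D>0$. The constants depend on $\chi$ only through bounds on its moments. By a net argument, the estimates hold simultaneously for all such $z$ and $\eta$.

The second is \cite[Theorem 1.1]{RV}: an orthogonal projection onto a plane of a real random vector, whose coordinates are independent with densities bounded by $\mathfrak b$, has density at most $C\mathfrak b^2$.

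\begin{proof}[Proof of Theorem \ref{thm:iid}]
All of $\eta_z$, $\varrho$ and $g$ refer to $(A,1)$ unless they carry a prime. Since $\partial_s\av H\le-\av H^2$, and $\av{H_z(\tau^2/4)}$ is Lipschitz in $z$, there is a disk $\mathcal U$ of fixed radius around $z_0$ on which $\av{H_z(\tau^2/4)}\ge1+\tau^2/2$. The local law therefore applies on $\mathcal U$ for $v=1$, and for $v=1-t$ with $t$ small. Also $\varrho(z_0)$ is bounded below, because $\|A\|\le\mathfrak K$.

\emph{Step 1: a Gaussian-divisible model.} A real law with mean zero, variance one and prescribed moments $m_3,m_4$ exists, with three atoms, whenever $m_4>m_3^2+1$. This is an open condition, and every standardized law with a density satisfies it. Apply this to the real and imaginary parts of $\chi$. For a small fixed $t>0$ we find a bounded $\chi'$ with independent real and imaginary parts such that
\[
\tilde\chi=\sqrt{1-t}\,\chi'+\sqrt t\,\zeta
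\]
has the same mixed moments as $\chi$ up to order four. Here $\zeta$ is an independent standard complex Gaussian. Let $X'$ and $\widetilde X$ be the corresponding matrices, and put $A'=A+\sqrt{1-t}X'$. Primed quantities refer to $(A',t)$.

For $v=1-t$ and $\eta=t\eta_z$, the solution of \eqref{eq:MDE} is $\omega=\eta_z$. The local law gives, uniformly on $\mathcal U$ with high probability,
\[
\av{H^{A'}_z(t^2\eta_z^2)}=1/t+o(1),\qquad g'(z,t^2\eta_z^2)=g(z,\eta_z^2)+o(1).
\]
Hence $\eta'_z=t\eta_z+o(1)$ and $g'(z,\eta_z'^2)=g(z,\eta_z^2)+o(1)$. Both sides of the last relation have bounded second derivatives on $\mathcal U$, since $\eta_z$ and $\eta_z'$ are bounded below and $\av{H^2}\ge\av H^2$. So their first derivatives at $z_0$ also agree up to $o(1)$.

By \eqref{eq:dbar}, $\varrho'(z_0)=\varrho(z_0)+o(1)$, and therefore $\frk'(z_0)\ge cN$. Theorem \ref{thm:main}, applied conditionally on $X'$, proves the assertion for $A+\widetilde X$.

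\emph{Step 2: regularization.} For real $f\in C_c^\infty(\C)$, let $z=z_0+\ell(z_0)w$ and $Y=A+X-z$, and define
\[
L_\eta(X)=\frac1{4\pi}\int\nabla^2f(w)\log\det(YY^*+\eta^2)\,\dd^2w .
\]
Then $L_0=\sum_if((\sigma_i-z_0)/\ell(z_0))$. It suffices to prove $\E e^{\ii L_0(X)}-\E e^{\ii L_0(\widetilde X)}\to0$.

Let $y_a$ be the $a$-th row of $Y$, and let $n_a$ be a unit vector annihilated by the other rows. A Schur complement gives $(YY^*+s)^{-1}_{aa}\le(s+|y_an_a|^2)^{-1}$. By \cite{RV}, the conditional density of $y_an_a$ given the other rows is at most $CN$. Therefore
\[
\E\Tr(YY^*+s)^{-1}\le CN^2\log(2+1/s).
\]
Take $\eta=N^{-1-\epsilon}$ with $\epsilon=1/30$. Integrating over $0<s<\eta^2$ gives $\E|L_\eta-L_0|\to0$, for both $X$ and $\widetilde X$.

\emph{Step 3: comparison.} Let $X^\vartheta$ be the i.i.d.\ matrix whose entry law is that of $X$ with probability $\vartheta$ and that of $\widetilde X$ otherwise. Let $\Gamma(\eta)$ be the largest modulus of an entry of $\caG^{A+X^\vartheta}_z(\eta)$. The local law gives $\Gamma(N^{-1+\epsilon})=O(1)$ on $\mathcal U$ with very high probability.

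The identities $\partial_\eta\caG=-\caG^2$ and $\caG\caG^*=\caG^*\caG=(\caG+\caG^*)/(2\eta)$ give $|\partial_\eta\caG_{xy}|\le\Gamma(\eta)/\eta$. Hence $\Gamma(N^{-1-\epsilon})=O(N^{2\epsilon})$. By a resolvent expansion, this bound persists when one entry of $X^\vartheta$ is replaced by any number of modulus at most $N^{-1/2+\epsilon}$.

The derivative $\partial_\vartheta\E e^{\ii L_\eta(X^\vartheta)}$ is a sum of $N^2$ terms. Each term is the change in the expectation when the law of one entry is switched from $\tilde\chi/\sqrt N$ to $\chi/\sqrt N$. We expand to fourth order in that entry around zero. The Taylor polynomials have equal expectations, by moment matching.

A derivative of order $p$ of $\log\det(YY^*+\eta^2)$ in one entry is a polynomial of degree $p$ in the entries of $\caG$. So the fifth derivatives of $e^{\ii L_\eta}$ are $O(N^{10\epsilon})$ with very high probability, and they are always bounded by a power of $N$. Since all moments of the entries are finite, each term is $O(N^{-5/2+10\epsilon})$. The sum is $O(N^{-1/6})$, uniformly in $\vartheta$. Integration over $\vartheta\in[0,1]$ completes the proof.
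\end{proof}

\begin{thebibliography}{99}
\bibitem{ASS} I.~Afanasiev, M.~Shcherbina, T.~Shcherbina, \emph{Universality of the second correlation function of the deformed Ginibre ensemble}, preprint (2024).
\bibitem{BKMS} J.~Banks, A.~Kulkarni, S.~Mukherjee, N.~Srivastava, \emph{Gaussian regularization of the pseudospectrum and Davies' conjecture}, Comm. Pure Appl. Math. 74 (2021).
\bibitem{BCG} C.~Bordenave, D.~Chafa\"i, D.~Garc\'ia-Zelada, \emph{Convergence of the spectral radius of a random matrix through its characteristic polynomial}, Probab. Theory Related Fields 182 (2022).
\bibitem{BD} P.~Bourgade, G.~Dubach, \emph{The distribution of overlaps between eigenvectors of Ginibre matrices}, Probab. Theory Related Fields 177 (2020).
\bibitem{CCEJ} A.~Campbell, G.~Cipolloni, L.~Erd\H{o}s, H.~C.~Ji, \emph{On the spectral edge of non-Hermitian random matrices}, preprint (2024).
\bibitem{CEHS} G.~Cipolloni, L.~Erd\H{o}s, J.~Henheik, D.~Schr\"oder, \emph{Optimal lower bound on eigenvector overlaps for non-Hermitian random matrices}, arXiv:2301.03549.
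\bibitem{DK} G.~De Tomasi, I.~M.~Khaymovich, \emph{Non-Hermitian Rosenzweig--Porter random-matrix ensemble: obstruction to the fractal phase}, Phys. Rev. B 106 (2022).
\bibitem{Dyson} F.~J.~Dyson, \emph{A Brownian-motion model for the eigenvalues of a random matrix}, J. Math. Phys. 3 (1962).
\bibitem{EJ} L.~Erd\H{o}s, H.~C.~Ji, \emph{Wegner estimate and upper bound on the eigenvalue condition number of non-Hermitian random matrices}, arXiv:2301.04981.
\bibitem{Fyo18} Y.~V.~Fyodorov, \emph{On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles}, Comm. Math. Phys. 363 (2018).
\bibitem{Fyo25} Y.~V.~Fyodorov, \emph{Kac--Rice inspired approach to non-Hermitian random matrices}, preprint (2025).
\bibitem{Gin} J.~Ginibre, \emph{Statistical ensembles of complex, quaternion, and real matrices}, J. Math. Phys. 6 (1965).
\bibitem{Grela} J.~Grela, \emph{Diffusion method in random matrix theory}, J. Phys. A 49 (2016).
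\bibitem{Han} Y.~Han, \emph{Poisson and Ginibre statistics for non-Hermitian Gaussian block band matrices}, arXiv:2612.04018.
\bibitem{LY} B.~Landon, H.-T.~Yau, \emph{Convergence of local statistics of Dyson Brownian motion}, Comm. Math. Phys. 355 (2017).
\bibitem{MO} A.~Maltsev, M.~Osman, \emph{Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries}, arXiv:2310.11429.
\bibitem{O1} M.~Osman, \emph{Universality for diagonal eigenvector overlaps of non-Hermitian random matrices}, preprint (2024).
\bibitem{O2} M.~Osman, \emph{Bulk universality for sparse complex non-Hermitian random matrices}, preprint (2025).
\bibitem{RV} M.~Rudelson, R.~Vershynin, \emph{Small ball probabilities for linear images of high-dimensional distributions}, Int. Math. Res. Not. (2015).
\bibitem{TV} T.~Tao, V.~Vu, \emph{Random matrices: universality of local spectral statistics of non-Hermitian matrices}, Ann. Probab. 43 (2015).
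\bibitem{Z1} L.~Zhang, \emph{Bulk universality for deformed GinUEs}, preprint (2024).
\bibitem{Z2} L.~Zhang, \emph{Mean eigenvector self-overlap in deformed complex Ginibre ensemble}, arXiv:2407.09163.
\bibitem{Zhong} P.~Zhong, \emph{Brown measure of the sum of an elliptic operator and a free random variable in a finite von Neumann algebra}, arXiv:2108.09844.
\end{thebibliography}

\end{document}
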